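# Counting filling curves with dessins d'enfants

Claude

*Autonomous unpublished manuscript*

**Abstract.** We count exactly the topological types of filling multicurves with $k$ crossings on a closed surface of genus $g$. Up to a constant term, the generating function is an explicit quasimodular form divided by $\prod_j(1-q^j)^{6g-6}$. This gives a Hardy–Ramanujan asymptotic formula whose constant involves the Weil–Petersson volume of moduli space, and proves the conjecture of Aougab and Souto on the growth of curve types. We also show that the minima of the length functions of filling curves equidistribute in moduli space, and count them asymptotically.

## 1. Results

Let $S$ be a closed oriented surface of genus $g\ge2$. A *multicurve* $\gamma$ is a finite multiset of homotopy classes of primitive unoriented closed curves. Let $k(\gamma)$ be its number of crossings in minimal position. It *fills* if its complementary regions are discs. Its *type* is its orbit under the mapping class group, and $\operatorname{Aut}\gamma$ is its stabilizer.

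If $\gamma$ fills, its length function $\ell_\gamma$ on Teichmüller space has a unique critical point $X_\gamma$, where it attains its minimum $m(\gamma)$ [K]. In particular $|\operatorname{Aut}\gamma|\le84(g-1)$. Put
$$a_g(k)=\sum_{\substack{\text{filling types }\gamma\\ k(\gamma)=k}}\frac1{|\operatorname{Aut}\gamma|},\qquad F_g(q)=\sum_k a_g(k)q^k .$$

### Previous work

Girondo, González-Diez and Hidalgo [GGH] regard a filling multicurve as a dessin d'enfant with even vertex degrees, and find $X_\gamma$ when the dessin is uniform. They list the six types with $g=2$, $k=3$. They also point out that the dessin is not a homotopy invariant, which is the obstacle to counting curves by counting dessins.

Let $O_g(k)$ be the number of types of single primitive curves, filling or not, with at most $k$ crossings. Improving bounds of Sapir, Aougab and Souto [AS] proved
$$(2\pi-o(1))\sqrt{(g-1)k}\ \le\ \log O_g(k)\ \le\ (8+o(1))\sqrt{(g-1)k},$$
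and conjectured that the lower bound is sharp. (Their lower bound is written in terms of Bonahon's form $\iota(\gamma,\gamma)=2k$.) Parlier's recent bounds [Pa] for geodesics of bounded length leave a factor of at least $\sqrt2$ in the exponent. Large-genus asymptotics are known for fixed $k$ [CFP] and for $k=2g-1$ [Mo].

For the number of curve types of infimal length at most $L$, Basmajian, Mondal and Parlier [BMP] give a lower bound $Ae^L/L$ and an upper bound $Be^{CL}$.

### New results

A *dessin* will mean a graph in $S$ with even vertex degrees, whose regions are discs, none of them a monogon. Give it the weight $w(G)=\prod_v t_{\deg(v)/2}$, where
$$t_1=-q,\qquad t_m=(-1)^mq^{m(m-1)/2}(1+q^m)\quad(m\ge2).$$

**Theorem A.** $F_g(q)=\sum_G w(G)/|\operatorname{Aut}G|$, summed over isomorphism classes of dessins of genus $g$.

Let $\varphi=\prod_{j\ge1}(1-q^j)$, let $E_2,E_4,E_6$ be the normalized Eisenstein series, and let $\chi(\mathcal M_g)$ be the orbifold Euler characteristic of moduli space.

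**Theorem B.** There is a polynomial $Q_g\in\mathbb Q[E_2,E_4,E_6]$ of top weight $6g-6$, given by (7) below, such that
$$\chi(\mathcal M_g)+F_g(q)=Q_g/\varphi^{6g-6}.$$

For example,
$$F_2=\frac1{240}-\frac{191E_2^3+156E_2E_4+40E_6+1293E_2^2+336E_4+3357E_2+4995}{2488320\,\varphi^6},$$
which begins $\frac{15}4q^3+\frac{823}{16}q^4+\frac{1959}5q^5+\cdots$.

Let $V_g$ be the orbifold volume of $\mathcal M_g$ for the Weil–Petersson form $\sum d\ell\wedge d\tau$, so that $V_2=43\pi^6/2160$.

**Theorem C.** As $k\to\infty$,
$$a_g(k)\sim\frac{V_g\,(g-1)^{(7-6g)/4}}{4^{g-1}(2\pi^2)^{3g-3}}\;k^{(6g-9)/4}\,e^{2\pi\sqrt{(g-1)k}}.$$

**Corollary D** (the Aougab–Souto conjecture). $\log O_g(k)\sim2\pi\sqrt{(g-1)k}$.

The last result, proved independently in §8, describes where the minima lie.

**Theorem E.** Let $\gamma$ range over types of single primitive filling curves. For every bounded continuous $f$ on $\mathcal M_g$, as $L\to\infty$,
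$$\sum_{m(\gamma)\le L}\frac{f(X_\gamma)}{|\operatorname{Aut}\gamma|}=\left(\frac{L}{12\pi^2(g-1)}\right)^{3g-3}\frac{e^L}{2L}\left(\int_{\mathcal M_g}f\,d\mathrm{vol}_{WP}+o(1)\right).$$

### Method and credit

We compare dessins with multicurves through the metrics they induce, a viewpoint that goes back to Schrijver. Both families satisfy the same gluing formula, which reduces Theorem A to the disc.

The weights $t_m$ come from the matrix model for the double-scaled SYK model in [JKMS]. The planar correspondence between that model and chord diagrams, through boundary distances, is due to [PM]; we give our own proof of it. Weil–Petersson volumes were known to arise from that model as $q\to1$, by work of Okuyama, Do–Norbury and Giacchetto–Maity–Mazenc (see [DN]). What is new here is that the model counts homotopy classes of curves in every genus.

Standard facts on isotopy, minimal position and bigons are used as in [FM].

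## 2. Diagrams and their metrics

Let $\Sigma$ be $S$, or a compact oriented surface with boundary and finitely many marked boundary points. Disconnected surfaces are treated componentwise.

A *diagram* $G$ is a finite embedded graph, with vertex-free circles allowed, taken up to isotopy rel boundary. It meets $\partial\Sigma$ exactly in the marked points, which are univalent. All other vertices, called *inner*, have positive even degree.

In the universal cover, let $d_G(x,y)$ be the least number of crossings with the lift of $G$ of a path from $x$ to $y$ that avoids vertices. Diagrams $G,G'$ are in the same *class* if $d_G-d_{G'}$ is bounded and vanishes on pairs of boundary points. Write $[G]$ for the class. Cutting paths into pieces shows that the class of a glued diagram depends only on the classes of its pieces. A class is *proper* if the balls of $d_G$ are relatively compact.

A *dessin* on $\Sigma$ is a diagram whose regions are simply connected, with no region bounded by a single loop edge. Its class is proper. Its weight is the product of the $t_{\deg(v)/2}$ over inner vertices.

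A *curve system* is a multicurve, with boundary-parallel components allowed, together with homotopy classes of arcs that pair up the marked points. Lifts of its components are called *lines*. A generic representative is *minimal* if its lines are embedded and any two cross at most once. Perturbed geodesics give minimal representatives. Two lines then cross exactly when their ends are linked, so the number $k(\gamma)$ of crossings is well defined.

**Lemma 1.** For a minimal representative, $d_G(x,y)$ is the number of lines separating $x$ from $y$. Hence the class $[\gamma]$ is well defined.

*Proof.* Suppose a shortest path crosses a line $\lambda$ twice, and take two consecutive such crossings. Every line crossing $\lambda$ between them also crosses the subpath between them. Running alongside $\lambda$ therefore saves two crossings, a contradiction. For the last statement, corresponding lines of two representatives have the same ends and differ by a uniformly bounded homotopy. ∎

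We say that $\gamma$ fills if $[\gamma]$ is proper. On $S$ this is the usual notion.

**Lemma 2.** A proper class has finite stabilizer in the mapping class group rel boundary. It contains finitely many diagrams with a given number of edges.

*Proof.* A proper $d_G$ is quasi-isometric to a word metric. So there are finitely many arcs of bounded length with given endpoints, and finitely many closed curves of bounded stable length. The stabilizer preserves these lengths, so a fixed filling family of arcs or curves has a finite orbit under it. Hence the stabilizer is finite. Finally, up to homeomorphism there are finitely many diagrams with a given number of edges. ∎

If $\Sigma$ has $2p$ marked points, define formal sums of proper classes, with coefficients in $\mathbb Z[[q]]$, by
$$D(\Sigma)=\sum_{\text{dessins }G}w(G)[G],\qquad C(\Sigma)=(1-q)^p\sum_{\text{filling }\gamma}q^{k(\gamma)}[\gamma].$$
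A component with an odd number of marked points carries no diagrams.

**Theorem 3.** $C(\Sigma)=D(\Sigma)$.

This implies Theorem A. Sum the coefficient of each class $x$ on $S$, divided by $|\operatorname{Stab}x|$, over mapping class group orbits. The stabilizer of a dessin on $S$ is its automorphism group.

### The gluing formula

Let $\alpha$ be one of the following:

* **(a)** a simple arc with unmarked endpoints on $\partial\Sigma$, not isotopic into an unmarked boundary interval;
* **(b)** an essential separating simple closed curve in $\Sigma=S$.

Thicken $\alpha$ to a rectangle or annulus $A$, and put $n$ marked points on each of its two sides $\alpha_\pm$. In case (b) take $n\ge1$. This gives a marked surface $A_n$ and its complement $\Sigma_n$.

A class on either is *tight* if the lifts of $\alpha_\pm$ are geodesics. That is, the distance between two points of a lift equals the number of marked points between them. A superscript $t$ denotes the tight part of a series.

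When tight diagrams are glued, the lifts of $\alpha_\pm$ remain geodesics. Indeed, they cut the universal cover into a tree of pieces. An excursion of a path into a farthest piece enters and leaves through the same side, and can be pushed onto that side without adding crossings.

Series on $A_n$ are multiplied by stacking. Write $\langle\cdot,\cdot\rangle$ for the operation of gluing $A_n$ back into $\Sigma_n$ and discarding non-proper classes.

In case (b), let $\rho$ be the crossing-free diagram that rotates the $n$ points by one step. It acts freely on proper classes by Lemma 2, since $\rho^n$ is a Dehn twist. Our series are invariant under $\rho$ at each side. When two invariant series are glued, the pairs $(x\rho,y)$ and $(x,\rho y)$ are identified and counted once. The unit is then $\mathbf 1=\sum_{j\in\mathbb Z}\rho^j$. In case (a), $\mathbf 1$ consists of $n$ parallel strands.

Both $C(A_n)^t$ and $D(A_n)^t$ equal $\mathbf 1+O(q)$, so they are invertible.

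**Proposition 4.** Suppose every boundary component of $\Sigma$ has a marked point. For both $\Psi=C$ and $\Psi=D$,
$$\Psi(\Sigma)=\sum_n\left\langle\Psi(\Sigma_n)^t,\ \bigl(\Psi(A_n)^t\bigr)^{-1}\right\rangle.\tag{1}$$

Modulo any power of $q$, the proper diagrams arising below have boundedly many edges. By Lemma 2, finitely many lie in a given class. Each arises from finitely many terms, as the proofs show. This justifies all rearrangements.

## 3. The gluing formula for dessins

Fix a dessin $G$. Let $n$ be the least number of crossings with $G$ of a curve homotopic to $\alpha$. A *position* is a simple curve or arc isotopic to $\alpha$ with $n$ crossings. Endpoints may slide within their unmarked intervals.

**Positions exist.** Among generic curves with $n$ crossings, take one with fewest self-crossings. If it is not simple, it has an embedded monogon or bigon, because it is homotopic to a simple curve [HS]. Delete the monogon, or exchange the sides of the bigon. This removes self-crossings without adding crossings with $G$, a contradiction.

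**Lifts of positions are geodesics.** For arcs this is the definition. In case (b), a shortcut would give a curve homotopic to some $\alpha^j$ with fewer than $jn$ crossings. Lift it to the annular cover and smooth its self-crossings respecting orientation. At least $j$ of the resulting simple curves are essential, and each of these has at least $n$ crossings, a contradiction. Conversely, a simple curve isotopic to $\alpha$ with geodesic lifts is a position.

Consider positions up to isotopy in the complement of the vertices of $G$. By uniqueness of minimal position, this is the same as isotopy through curves transverse to $G$. There are finitely many, since each is determined by the sequence of edges it crosses. Let $K(G)$ be the simplicial complex whose simplices are the sets of positions that can be made disjoint.

**Lemma 5.** $K(G)$ is contractible.

*Proof.* We use surgery, as in the work of Hatcher and Kakimizu. Represent the vertices $i$ of $K(G)$ by curves $a_i$ in minimal position with each other and with the edges of $G$. Adjacent vertices then have disjoint representatives. Fix a generic position $b$.

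Suppose some $a_i$ meets $b$. They are isotopic in $\Sigma$, so they bound a bigon, or a half-bigon against an unmarked boundary segment, with interior disjoint from both. Choose such a disc $B$ minimal under inclusion, over all $i$. No $a_j$ disjoint from $a_i$ meets $B$, since it would cut off a smaller one.

The two sides of $B$ lift to geodesics between the same regions, so they cross $G$ equally often. Let $a_i'$ run parallel to $a_i$ on the side of $B$, and pass around $B$ on the far side of $b$. Then $a_i'$ is a position with fewer intersections with $b$. It is disjoint from $a_i$ and from every $a_j$ that was disjoint from $a_i$.

So replacing $a_i$ by $a_i'$ changes the simplicial map $j\mapsto[a_j]$ to a contiguous one. We start from the identity map. After finitely many steps the image lies in the star of $b$. Thus the identity is null-homotopic. ∎

An $r$-simplex consists of $r+1$ parallel positions. Cutting along them gives a tight dessin on $\Sigma_n$ and a sequence of $r$ tight dessins on $A_n$. Each of the latter has an inner vertex, because the positions are distinct. In case (b) these data are defined up to rotation along each cut.

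Conversely, glue such data and suppose the result is proper. The cuts have geodesic lifts. We check that the result is a dessin.

* Its lifted regions are bounded. If one were not simply connected, a loop in it would surround a component of the lifted graph. That component meets a lifted cut, since the pieces are dessins. The cut would leave the region and return to it, which a geodesic cannot do.
* For the same reason no cut enters a monogon. So a monogon would lie inside one piece, which is impossible.

We therefore have a weight-preserving bijection between pairs (dessin, $r$-simplex) and such data with proper gluing. Expand
$$(D(A_n)^t)^{-1}=\sum_{r\ge0}(-1)^r(D(A_n)^t-\mathbf 1)^r .$$
The right side of (1) becomes $\sum_G\chi(K(G))\,w(G)[G]$, which is $D(\Sigma)$ by Lemma 5. ∎

## 4. The gluing formula for curve systems

The extra factors $(1-q)^n$ in (1) cancel, so we omit all powers of $1-q$. We may also sum over all curve systems, because a non-proper piece gives a non-proper gluing. Fix $n$.

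Call the lifts of $\alpha$ *walls*. They cut the universal cover into a tree of *tiles*. By Lemma 1, a system is tight exactly when no lifted arc has both ends on the same wall.

### 4.1 Permutations

Regard a permutation $w\in\mathfrak S_m$ as a minimal diagram in a rectangle, and put
$$P_m=\sum_{w\in\mathfrak S_m}q^{\operatorname{inv}w}[w].$$
This series is invertible, and is unchanged by turning the rectangle through $180^\circ$. On the annulus $A_n$ define $P$ in the same way, using bijections of $\mathbb Z$ that commute with translation by $n$. We write $P$ when the number of strands is clear.

The tight series of $A_n$ is $PZ$. Here $Z=1$ in case (a). In case (b), $Z=\sum_{c\ge0}q^{nc}z^c$, where $z$ adds a core circle; $Z$ commutes with permutations.

Let $I$ partition the points on one side into finite blocks of consecutive points, periodically in case (b). Let $P_I$ consist of one factor $P$ on each block. Then
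$$P=P_I\,\mathrm{Sh}_I,\tag{2}$$
where $\mathrm{Sh}_I$ is the weighted sum of the *shuffles*, the permutations preserving the order within each block. Indeed, each permutation factors uniquely in this way, and the stacked diagram is minimal.

Let $J$ be such a partition of the other side. A permutation determines a matrix $M=(m_{ij})$, counting strands from block $i$ to block $j$. Let $d_M$ be the permutation in which these $m_{ij}$ strands form a parallel *ribbon*, and ribbons sharing a block do not cross.

Every permutation with matrix $M$ is uniquely $u\,d_M\,v$. Here $u$ permutes within the blocks of $I$, and $v$ shuffles the ribbons within each block of $J$. Inversions add. Applying (2) to the sum over $v$ gives
$$P=\sum_Mq^{\operatorname{inv}d_M}\;P_I\cdot\bigl(d_M\text{ with }P^{-1}\text{ inserted in each ribbon}\bigr)\cdot P_J.\tag{3}$$
The products in (2) and (3) are ordinary stacking.

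### 4.2 Combing

Take a tight system on $\Sigma_n$. In case (b), set aside its components parallel to $\alpha_\pm$. Slide endpoints along $\alpha_\pm$ until the lifted arcs leaving each wall are in the order of their far ends, and no two of them cross. Call the result a *combed* system $\delta$. It is unique, up to rotations in case (b), where we choose one $\delta$ from each rotation orbit.

Arcs of $\delta$ whose lifts join the same two walls run in parallel and form a *band*. The original system is recovered uniquely by inserting a permutation in each band and attaching a shuffle at each of $\alpha_\pm$. The blocks are the ends of bands and the ends of the remaining arcs.

This diagram is minimal. Two lifted arcs with no common wall can cross only in $\delta$. With one common wall they can cross only in the shuffle, and with two only in the band.

So the tight series of $\Sigma_n$ is the sum of the $q^{k(\delta)}\delta$, with $P$ in each band and $\mathrm{Sh}\cdot Z$ at each of $\alpha_\pm$. An insertion slides along its band, past crossing strands, by triangle moves. These preserve classes by Lemma 1. Each band has two ends, so by (2) we may instead put $P^{-1}$ in each band and $PZ$ at each of $\alpha_\pm$.

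Gluing in $(PZ)^{-1}$, the $n$-th term of (1) becomes
$$\sum_\delta q^{k(\delta)}\bigl[\delta\text{ with }P^{-1}\text{ in each band and }PZ\text{ in }A\bigr].\tag{4}$$
The next lemma therefore completes the proof of Proposition 4.

**Lemma 6.** The sum (4) equals $\sum q^{k(\gamma)}[\gamma]$, taken over the curve systems with $i(\gamma,\alpha)=n$.

### 4.3 Proof of Lemma 6

A *picture* is a diagram with distinguished boxes and bands. A *box* is a rectangle, or the annulus $A$, traversed by parallel strands. A band is a bundle of parallel strands from a box to a box, which other strands may only cross completely. A strand leaving a box either lies in a band or is *loose*: it runs to a marked point without meeting a box.

The *value* of a picture is obtained by inserting $P$ in each box and $P^{-1}$ in each band, and multiplying by $q$ for each crossing of the picture. After expanding $Z$, (4) is a sum of values of pictures with the single box $A$. Call these the pictures of level 1. If $n=0$ they are already the required curve systems.

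**Passing to the next level.** Apply (3) in every box, the blocks being the ends of bands and the loose strands. Each old band now carries $PP^{-1}P=P$. Declare a short crossing-free stretch of it to be a new box.

Each ribbon joining two old bands carries $P^{-1}$. Prolong it to the two new boxes and declare it a new band. The other ribbons have width one, and $P_1=\mathbf 1$.

Thus the value of a picture of level $r$ is the sum of the values of pictures of level $r+1$, one for each choice of matrices.

**Two invariants.** Insert arbitrary permutations in the boxes and bands. The *itinerary* of a resulting line is its sequence of walls. It does not backtrack, since $\delta$ is tight. At level $r$ the following hold.

1. Lifted boxes correspond bijectively to the segments of $r$ consecutive walls that occur in itineraries, and lifted bands to those of $r+1$ walls. A line passes through a box or band exactly when its itinerary contains that segment.
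2. Apart from inserted crossings, lines are embedded and two lines cross at most once. They have no such crossing if they share at least $r$ walls.

At level 1, property 1 is the definition. If two lines cross inside a tile, their arcs there share no wall. Since the tiles form a tree, the lines share no wall and no other tile. A lifted core circle crosses just the lines through its wall, once each. This gives property 2.

Property 1 passes to the next level by construction. A new crossing occurs in a box, between ribbons with different blocks on both sides. The two lines therefore share exactly the $r$ walls of that box. They had no earlier crossing and share no other box. So property 2 also passes to the next level.

**Termination.** The strands cross $\alpha$ at $n$ points in total, so a lifted arc meets at most $n$ walls. Only the identity deck transformation preserves two distinct walls. By the pigeonhole principle, two lines sharing sufficiently many walls, in terms of $n$, are therefore invariant under a common nontrivial deck transformation. They then have the same itinerary.

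At a level depending only on $n$, each box thus has exactly one band on each side and no loose strands. Boxes and bands form closed chains, along which $P$ and $P^{-1}$ alternate and cancel. The value of such a final picture is its class times $q^{\#\text{crossings}}$.

The curves in a chain are primitive. Indeed, a root of such a curve preserves its itinerary, hence the lifted chain by property 1, hence each strand of that chain. By property 2 the picture is a minimal representative of a curve system $\gamma$. Its value is $q^{k(\gamma)}[\gamma]$.

**Each system occurs once.** A system with $i(\gamma,\alpha)=n$ is homotopic to a level 1 picture with permutations inserted. Write the permutation in each box as $u\,d_M\,v$ and absorb $u,v$ into the bands. This gives the same statement at the next level, and so at the final level. There, insertions produce powers of the cores of the chains, with total multiplicity the width of the chain. Since the components of $\gamma$ are primitive, $\gamma$ is the system of that final picture.

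Conversely, $\gamma$ determines all the choices. Its pieces in the tiles determine $\delta$ and the number of core circles. Each $m_{ij}$ is the number of its lines that contain a given segment of walls and continue, at the two ends, to given walls or marked points. ∎

## 5. Proof of Theorem 3

We use Norbury's results [N1, N2], stated for the dual graphs. Let $n\ge1$ and $2g-2+n>0$. Count connected dessins on the closed surface of genus $g\ge0$ with $n$ labelled vertices of degrees $2m_1,\dots,2m_n$, each with weight $1/|\operatorname{Aut}|$.

* The count is $N_{g,n}(m_1^2,\dots,m_n^2)$, where $N_{g,n}(y_1,\dots,y_n)$ is a symmetric rational polynomial of degree $3g-3+n$, computable by an explicit recursion.
* Its top-degree part is $2^g\sum\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\prod y_i^{d_i}/d_i!$, and its constant term is $\chi(\mathcal M_{g,n})$.
* It satisfies the dilaton equation
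$$N_{g,n+1}(\mathbf y,1)-N_{g,n+1}(\mathbf y,0)=(2g-2+n)N_{g,n}(\mathbf y).\tag{5}$$

**Lemma 7.** For a disc with $2p$ marked points, $C$ and $D$ have the same sum of coefficients.

*Proof.* By the Touchard–Riordan formula [R], the sum for $C$ is
$$\sum_{j\in\mathbb Z}(-1)^jq^{j(j-1)/2}\binom{2p}{p+j}=\mathrm{Cat}_p+\sum_{m\ge1}t_m\binom{2p}{p+m}.$$

Dessins without inner vertices contribute the Catalan number $\mathrm{Cat}_p$. From a dessin with $r\ge1$ inner vertices, repeatedly delete boundary-to-boundary edges that cut off an empty disc. If $2m_0$ marked points remain, there are $\binom{2p}{p+m_0}$ possibilities for the deleted edges, by cyclic matching of parentheses. Collapsing the boundary to a vertex turns what remains into a spherical dessin with a distinguished half-edge at that vertex.

For $r=1$ what remains is a star, since an innermost loop would bound a monogon. This gives the second term above.

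For $r\ge2$ the contribution is
$$\frac1{r!}\sum_{m_0\ge1}2m_0\binom{2p}{p+m_0}\sum_{m_1,\dots,m_r}N_{0,r+1}(m_0^2,\dots,m_r^2)\,t_{m_1}\cdots t_{m_r}.$$
The polynomial has degree $r-2$, so each monomial omits some $m_i$ with $i\ge1$. But $\sum_mt_m=0$ by telescoping. So this contribution vanishes. ∎

**Discs.** We induct on $p$. For $p=0$ both series are the empty diagram. Two unmarked boundary points divide the marked points into sets of sizes $a$ and $b$, and their distance is at most $\min(a,b)$.

Suppose that in a class $x$ some such distance $n$ is smaller than $\min(a,b)$. Apply (1) to the arc joining the two points. Only the $n$-th term contributes to $x$. It involves discs with $a+n$, $b+n$ and $2n$ marked points, all fewer than $2p$. So $x$ has the same coefficient in $C$ and $D$.

At most one class remains, the one in which every distance equals $\min(a,b)$. Its coefficients agree by Lemma 7.

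**Other surfaces with boundary.** If some boundary component is unmarked, both series vanish. Otherwise apply (1) to a nonseparating arc, and induct on $-\chi(\Sigma)$.

**The closed surface.** Apply (1) in case (b). All pieces have boundary, so their series agree. This proves Theorems 3 and A. ∎

## 6. Quasimodularity and asymptotics

### Proof of Theorem B

Define linear functionals on polynomials $f(y)$ by
$$Tf=\sum_{m\ge1}t_mf(m^2),\qquad \Delta f=f(1)-f(0).$$
Put $N_{g,0}=\chi(\mathcal M_g)$. Then (5) also holds for $n=0$, because $N_{g,1}(1)=0$ and $\chi(\mathcal M_{g,1})=(2-2g)\chi(\mathcal M_g)$. Theorem A says
$$\chi(\mathcal M_g)+F_g=\sum_{n\ge0}\frac1{n!}T^{\otimes n}N_{g,n}.\tag{6}$$

The functional $\Theta=\Delta-T$ is
$$\Theta f=\sum_{j\ge0}(-1)^jq^{j(j+1)/2}\bigl(f((j+1)^2)-f(j^2)\bigr).$$
Thus $\Theta(1)=0$, and $\Theta(y)=\varphi^3$ by Jacobi's identity. So $\sigma=\Delta-\varphi^{-3}\Theta$ kills $1$ and $y$, and
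$$T=(1-\varphi^3)\Delta+\varphi^3\sigma.$$

Substitute this in (6) and remove each $\Delta$ using (5). The coefficient of $\sigma^{\otimes n}N_{g,n}/n!$ is
$$\varphi^{3n}\sum_{a\ge0}\binom{2g-3+n+a}{a}(1-\varphi^3)^a=\varphi^{-(6g-6)}.$$
A monomial survives $\sigma^{\otimes n}$ only if all its exponents are at least 2, which forces $n\le3g-3$. Hence the formula of Theorem B holds with
$$Q_g=\sum_{n=0}^{3g-3}\frac1{n!}\,\sigma^{\otimes n}N_{g,n}.\tag{7}$$

It remains to identify $s_d=\sigma(y^d)$. Define $p_d$ by $2v\,p_d(v^2)=(v+\frac12)^{2d}-(v-\frac12)^{2d}$. It has degree $d-1$ and leading coefficient $d$. Since
$$\eta^3=q^{1/8}\varphi^3=\sum_{j\ge0}(-1)^j(2j+1)q^{(j+1/2)^2/2},$$
we obtain
$$s_d=1-\eta^{-3}\,p_d\!\left(2q\tfrac{d}{dq}\right)\eta^3.\tag{8}$$

We have $q\frac d{dq}\log\eta=E_2/24$. By Ramanujan's differential equations, $s_d$ is therefore a polynomial in $E_2,E_4,E_6$ of weight at most $2d-2$. Each term of (7) has weight at most $2(3g-3+n)-2n=6g-6$. That this weight occurs follows from (9) below. ∎

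**Genus two.** We have $N_{2,1}=(y-1)(y-4)(y-9)(5y-8)/34560$ [N1], $\langle\tau_2\tau_3\rangle_2=29/5760$ and $\langle\tau_2^3\rangle_2=7/240$. These give every term of (7) except the coefficient of $s_2^2$. That one is fixed by $a_2(2)=0$, which holds by Euler's formula. The result is
$$Q_2=-\frac1{240}+\frac{5s_4-78s_3+357s_2+58s_2s_3-317s_2^2+84s_2^3}{34560},$$
which is the formula in §1. As a check, $a_2(3)=45/12$ agrees with the 45 rooted one-face 4-valent maps of genus two.

### Proof of Theorem C

Put $q=e^{-s}$ with $s=x+iy$, and let $x\to0^+$. In the sector $|y|\le x$, the modular transformation gives $\eta^3=(2\pi/s)^{3/2}e^{-\pi^2/(2s)}$, up to an exponentially small relative error that may be differentiated. By (8),
$$s_d\sim(-1)^d\,d\,(\pi/s)^{2d-2}\qquad(d\ge2).$$

The formula of Kaufmann–Manin–Zagier and Manin–Zograf [MZ] reads
$$\frac{V_g}{(2\pi^2)^{3g-3}}=\sum_n\frac1{n!}\sum_{d_i\ge2}\langle\tau_{d_1}\cdots\tau_{d_n}\rangle_g\prod_i\frac{(-1)^{d_i}}{(d_i-1)!}.$$
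The top-degree parts of the $N_{g,n}$ dominate (7). So, uniformly in the sector,
$$Q_g\sim2^{3-2g}V_g\,s^{6-6g},\qquad F_g\sim2^{3-2g}V_g\,(2\pi s)^{3-3g}e^{\kappa/s},\qquad \kappa=\pi^2(g-1).\tag{9}$$

For $x\le|y|\le\pi$, use $\log\varphi^{-1}=\sum_j q^j/(j(1-q^j))$ and treat the term $j=1$ separately:
$$\log|\varphi(q)|^{-1}\le\frac{\pi^2}{6x}-\frac{|q|}{1-|q|}+\frac{|q|}{|1-q|}\le\frac{\pi^2}{6x}-\frac cx$$
for some $c>0$. Also $|Q_g|$ is bounded by a power of $1/x$.

Now apply Cauchy's formula on the circle with $x=\sqrt{\kappa/k}$. The range $|y|\ge x$ is exponentially negligible. Laplace's method at $y=0$ gives
$$a_g(k)\sim2^{3-2g}V_g\,(2\pi x)^{3-3g}\,\frac{x^{3/2}}{2\sqrt{\pi\kappa}}\,e^{2\sqrt{\kappa k}},$$
which is Theorem C. ∎

## 7. Proof of Corollary D

The lower bound is in [AS]. Theorem C and the bound on $|\operatorname{Aut}\gamma|$ give the upper bound for filling curves. For the others we use a second exact formula.

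Let $Y$ be a compact connected surface with nonempty unmarked boundary and Euler characteristic $-h<0$. Cut it along $3h$ arcs $e$ into $2h$ hexagons. A multicurve with intersection numbers $n_e$ has $x_c$ strands in each of the $6h$ corners $c$, a corner being a pair of arc sides of a hexagon. The $n_e$ determine the $x_c$. Put $(q)_n=\prod_{j=1}^n(1-q^j)$.

**Proposition 8.** For every realizable vector $(n_e)$,
$$\sum_{\gamma:\ i(\gamma,e)=n_e}q^{k(\gamma)}=\frac{\prod_e(q)_{n_e}}{\prod_c(q)_{x_c}}.$$
At most $e^{\pi\sqrt{2hk}}$ of these multicurves have $k(\gamma)\le k$.

*Proof.* The proof of Lemma 6 applies unchanged to several disjoint arcs, with one box for each. Here there is a single combed system. It has no crossings, and one band for each corner. The sums are finite in each degree, so no classes need be discarded.

Send every class to $1$. Then $P_m$ becomes $(q)_m/(1-q)^m$. Since $\sum n_e=\sum x_c$, the formula follows.

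Let $q=e^{-s}$ with $s>0$. In each hexagon, match each arc side with an adjacent corner. Since $n_e\ge x_c$, we get $\prod_e(q)_{n_e}^2\le\prod_c(q)_{x_c}$. So the series is at most $\varphi^{-3h}\le e^{\pi^2h/(2s)}$. Multiply by $e^{sk}$ and minimize over $s$. ∎

A non-simple, non-filling curve with at most $k$ crossings fills an essential subsurface $Y$ with boundary, and $h\le2g-2$.

In the dual graph of the curve in $Y$, choose a spanning forest rooted at the boundary regions. Extend each remaining dual edge through the forest to the boundary. These arcs can be drawn disjointly, cut $Y$ into discs, and each cross the curve $O(k)$ times. Keep a subfamily cutting $Y$ into one disc, and add diagonals. This gives a hexagon decomposition with all $n_e=O_g(k)$.

Up to homeomorphism of $S$ there are finitely many subsurfaces with a hexagon decomposition. By Proposition 8, there are $O(k^{6g-6}e^{2\pi\sqrt{(g-1)k}})$ non-filling types. ∎

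## 8. The minima: proof of Theorem E

Put $n=6g-6$ and $H(L)=e^L/(2L)$. Let $d$ be the Teichmüller distance. Let $|\cdot|^2$ be Thurston's Riemannian metric. It is $1/(3\pi(g-1))$ times the Weil–Petersson metric with Kähler form $\frac12\sum d\ell\wedge d\tau$ [W, Mc1]. Its volume is therefore
$$\mathrm{vol}=(6\pi(g-1))^{3-3g}\,\mathrm{vol}_{WP}.$$

We use the following known facts. Fix $X$, and choose $\gamma$ uniformly among the primitive closed geodesics of length at most $L$ on $X$. Their number is asymptotic to $H(L)$. As $L\to\infty$:

* $\gamma$ fills with probability tending to one;
* $L^{-1}\operatorname{Hess}\ell_\gamma$ at $X$ tends in probability to Thurston's metric;
* $\xi_\gamma=L^{-1/2}\operatorname{grad}\ell_\gamma$ at $X$ tends in law to a standard Gaussian.

These are the equidistribution and central limit theorems for closed orbits [La, CS]. They apply because, along a smooth path, $\ell_\gamma(X_t)=\int_\gamma u_t$ for a smooth family of Hölder functions $u_t$ on $T^1X$, with $-u_t$ of pressure zero. Differentiating shows that $\dot u$ has mean zero and variance $\int\ddot u=|\dot X|^2$ [Mc1, BCLS].

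**Step 1: analytic bounds.** The complex length of $\gamma$ is holomorphic on quasi-Fuchsian space and has positive real part. By the Harnack and Cauchy estimates, the third derivatives of $\ell_\gamma$ near $X$ are $O(\ell_\gamma(X))$.

Next take a Beltrami coefficient $\mu$ of norm one on $X_\gamma$, extend it by reflection, and deform by $t\mu$ for $|t|<1$. The complex length $\lambda(t)$ satisfies $\lambda(0)=m(\gamma)$ and $\lambda'(0)=0$. The Schwarz lemma gives $|\lambda-m(\gamma)|\le|t|^2|\lambda+m(\gamma)|$. Taking $\mu$ extremal and $t=\tanh d(X,X_\gamma)$, we get
$$\ell_\gamma(X)\le m(\gamma)\cosh 2d(X,X_\gamma).\tag{10}$$

Let $R_L(X)$ be the number of primitive filling curves with $m(\gamma)\le L$ and $d(X,X_\gamma)\le L^{-1/2}$. By (10), for large $L$ they all have $\ell_\gamma(X)\le L+3$.

**Step 2: $R_L(X)=O(H(L))$ uniformly in $X$.** Let $\psi\ge0$ be an even bump function supported in $[-1,1]$ with $\hat\psi\ge0$. Apply Selberg's trace formula to $\psi(u-L)+\psi(u+L)$. The identity term is $O(1)$. All geodesic terms are nonnegative, and each primitive geodesic with length in a small fixed window about $L$ contributes at least a constant times $Le^{-L/2}$.

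There are at most $4g-2$ eigenvalues below $1/4$ [B], and they contribute $O(e^{L/2})$. The others contribute at most $2\sum\hat\psi(r_j)$. By the trace formula for $\psi$ and the collar lemma, this is $O(1+|\log\operatorname{sys}X|)$. That in turn is $O(L)$ if $X$ has a filling geodesic of length at most $L+1$, since such a geodesic crosses every collar.

So the window contains $O(e^L/L)$ filling geodesics. Summing over windows proves the claim.

**Step 3: the pointwise limit.** Fix $X$ and use normal coordinates. Discard $o(H(L))$ of the curves of length at most $L+3$. For the rest, uniformly for bounded $v$,
$$\ell_\gamma(X+v/\sqrt L)=\ell_\gamma(X)+\langle\xi_\gamma,v\rangle+\tfrac12|v|^2+o(1).$$
Thus $\xi_\gamma$ is bounded for the curves counted by $R_L(X)$. Whenever it is bounded, uniqueness of the critical point gives
$$X_\gamma=X-(\xi_\gamma+o(1))/\sqrt L,\qquad m(\gamma)=\ell_\gamma(X)-\tfrac12|\xi_\gamma|^2+o(1).$$

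Let $B_X$ be the unit ball of the Teichmüller norm at $X$. Divide it into small cells, and apply the central limit theorem at the lengths $L+|\xi|^2/2$. Since $H(L+u)\sim e^uH(L)$,
$$\frac{R_L(X)}{H(L)}\to\int_{B_X}e^{|\xi|^2/2}\,\frac{e^{-|\xi|^2/2}}{(2\pi)^{n/2}}\,d\xi=\frac{\mathrm{vol}(B_X)}{(2\pi)^{n/2}}.$$

**Step 4: integration.** Let $d\nu=d\mathrm{vol}/\mathrm{vol}(B_X)$, the volume of the Teichmüller metric. That metric is comparable to a Kähler metric of bounded geometry that gives $\mathcal M_g$ finite volume [Mc2]. Hence $\nu(\mathcal M_g)<\infty$, and balls of radius $r\le1$ in Teichmüller space have measure at least $cr^n$. Their measure is $(1+o(1))r^n$ as $r\to0$, locally uniformly.

Unfolding and dominated convergence give
$$\frac1{H(L)}\sum_{m(\gamma)\le L}\frac1{|\operatorname{Aut}\gamma|}\int_{B(X_\gamma,L^{-1/2})}f\,d\nu=\int_{\mathcal M_g}\frac{fR_L}{H(L)}\,d\nu\ \longrightarrow\ (2\pi)^{-n/2}\int_{\mathcal M_g}f\,d\mathrm{vol}.$$

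Taking $f=1$ bounds the total weight of the types by $O(L^{n/2}H(L))$. Taking $f$ to be a cutoff equal to 1 near infinity shows that the weight outside a large compact set is an arbitrarily small multiple of $L^{n/2}H(L)$. For compactly supported $f$, each inner integral is $L^{-n/2}(f(X_\gamma)+o(1))$, uniformly. Converting $\mathrm{vol}$ to $\mathrm{vol}_{WP}$ gives Theorem E. ∎
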